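\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts}
\usepackage{url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{NotConv}[thm]{Notation and Conventions}
\newtheorem{setting}[thm]{Setting}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\acl}{\mathrm{acl}^{eq}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\mathbb{F}_p^{alg}}

\title{Galois Groups of Simple Fields of Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite field of positive characteristic with a simple theory is generically bounded: outside a non-generic set, the separable polynomials of a given degree all split in one finite extension. We deduce that such a field has finitely many solvable extensions of each degree, that its Brauer group is trivial, and that its absolute Galois group is that of a PAC field. It follows that every division ring of positive characteristic with a simple theory is commutative. No hypothesis of rank, largeness or perfection is needed. This generalizes the recent theorem of Conant, Freitag, Terry and Ye on stable fields.
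\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{ChRa}, Chatzidakis and Ramsey constructed measures on bounded perfect PAC fields, starting from the fact that the absolute Galois group of such a field is small and projective. They regarded these fields as a test case for questions about simple theories. In this paper, we go in the opposite direction, and derive much of this Galois theory from simplicity alone. Let $K$ be an infinite field of positive characteristic whose theory is simple. We show that the generic polynomials of a given degree over $K$ have only finitely many splitting fields (Theorem \ref{thm1}), that $K$ has only finitely many solvable extensions of each degree (Theorem \ref{thm2}), and that $\Br(K)=0$ and $\gal(K)$ is projective (Theorem \ref{thm3}). With a result of Milliet \cite{Mi}, this gives Wedderburn's theorem for division rings of positive characteristic with a simple theory. When $K$ is perfect, we also find that every translation invariant measure on $K^d$ concentrates on types of the same Galois-theoretic form as those which carry the measures of \cite{ChRa}.

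The problem behind these results is the conjecture that the infinite simple fields are exactly the bounded PAC fields (see \cite[Conjecture 1.1]{PW}). Bounded PAC fields are simple \cite{H,CP}, and the other PAC fields are not \cite{C}. Most of what is known about the converse needs an additional hypothesis. Supersimple fields are perfect and bounded, by Pillay and Poizat \cite{PP}, and have trivial Brauer group, by Pillay, Scanlon and Wagner \cite{PSW}. Pillay and Walsberg \cite{PW} proved that large simple fields are bounded, and that the perfect ones have trivial Brauer group (see also \cite{KMW}). In these arguments the rank, or largeness, is used to show that the image of a separable finite-to-one polynomial map is generic. For a general simple field this was not known even for $x\mapsto x^2$. As far as we know, the only general restriction on the Galois group was the theorem of Kaplan, Scanlon and Wagner \cite{KSW} that there are finitely many Artin--Schreier extensions. We do not prove the whole conjecture in positive characteristic: the non-solvable extensions given by non-generic polynomials, and the PAC property itself, remain open.

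The closest earlier work is that of Conant, Freitag, Terry and Ye \cite{CFTY}, who proved that infinite stable fields of positive characteristic are separably closed. They separate the elements $x$ of a finite subfield by the power classes of $b-x$, for a generic $b$. They then apply powers of the Frobenius to $b$, and obtain a formula whose traces form a chain of finite fields. We take this idea from them. Their argument uses the uniqueness of the generic type, the inclusion $\Fpbar\subseteq K$, and the absence of the order property, and all three can fail in a simple field.

Our proof runs as follows. Suppose that the splitting field of some generic polynomial is not algebraic, as an imaginary element. Local character then shows that finitely many splitting fields suffice to distinguish a generic element from all other elements of $K$. This makes the powers of the Frobenius uniformly definable on the largest perfect subfield of $K$. Next we consider the images of the maps $x\mapsto x^{p^m}/x$ and $x\mapsto x^{p^m}-x$, and show that their cosets witness the tree property, unless $\gal(K)$ is procyclic. These two steps occupy Section 3. In Section 4, we deduce the main theorems and give their applications.

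\section{Preliminaries}

\begin{NotConv}
All fields have characteristic $p>0$ and lie in a large algebraically closed field. We write $K^s$ and $K^{alg}$ for the separable and algebraic closures of $K$, and $\gal(K)$ for $\gal(K^s/K)$. The Frobenius map $x\mapsto x^p$ is denoted by $\varphi$, and is applied to tuples coordinatewise. We set $\wp(x)=x^p-x$.

A \emph{simple field} is an infinite field $K$, possibly with additional structure, whose theory $T$ is simple. Any infinite field interpretable in a simple theory is simple, and in particular so are the finite extensions of $K$. Unless we say otherwise, $K$ is sufficiently saturated and sets of parameters are small. We put
$$P=P_K=\bigcap_{r}\varphi^r(K).$$
This is a perfect subfield of $K$, type-definable over $\emptyset$, and it is infinite by compactness. A reader interested only in perfect fields may take $P=K$ throughout.
\end{NotConv}

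\begin{defn}
Let $K$ be a field.
\begin{enumerate}
\item $K$ is \emph{PAC} if $V(K)\neq\emptyset$ for all absolutely irreducible $K$-varieties $V$.
\item $K$ is \emph{bounded} if it has finitely many separable extensions of each degree.
\item For a monic $f\in K[Y]$, we let $K_f$ be the intersection of $K^s$ with the splitting field of $f$ over $K$.
\end{enumerate}
\end{defn}

\begin{lem}\label{splitting}
Let $F(z,Y)\in\Fp[z,Y]$ be monic in $Y$, where $z$ is a tuple of variables. For tuples $z,z'$ in $K$, write $z\,E_F\,z'$ if $K_{F(z,Y)}=K_{F(z',Y)}$. Then $E_F$ is a $\emptyset$-definable equivalence relation, and $z\,E_F\,\varphi(z)$ for all $z$.
\end{lem}

\begin{proof}
The roots of $F(\varphi(z),Y)$ are the $p$-th powers of the roots of $F(z,Y)$. Hence one splitting field is purely inseparable over the other, and $z\,E_F\,\varphi(z)$. If $p^r\geq\deg_YF$, then the roots of $F(\varphi^r(z),Y)$ are separable over $K$, so they generate $K_{F(z,Y)}$. Finally, equality of the splitting fields of two polynomials of bounded degree is a first-order condition on their coefficients, because the extensions of $K$ of bounded degree are uniformly interpretable in $K$.
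\end{proof}

\subsection*{Generic elements}
Let $K$ be a simple field. Independence will always mean non-forking independence. Let $G$ be one of the additive groups $K^d$ or $P^d$. An element $g\in G$ is \emph{generic in $G$ over $A$} if, whenever $h\in G$ is independent from $g$ over $A$, the element $g+h$ is independent from $h$ over $A$. For the following, see \cite[Section 3]{P} or \cite[Section 4.1]{W}.

\begin{fact}\label{generics}
\begin{enumerate}
\item Generic elements exist over every $A$. They form a set which is type-definable over $A$, and none of them is algebraic over $A$.
\item If $A\subseteq B$, then $g$ is generic over $B$ if and only if it is generic over $A$ and independent from $B$ over $A$.
\item Genericity over $A$ is preserved by translation by elements of $G\cap\mathrm{dcl}(A)$, and by group automorphisms of $G$ which are relatively definable over $A$.
\item A pair $(g,h)$ is generic in $G\times H$ over $A$ if and only if $g$ is generic in $G$ over $A$ and $h$ is generic in $H$ over $Ag$.
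\item An $A$-definable set $X\subseteq K^d$ contains an element generic in $G$ over $A$ if and only if $G\cap\bigcap_{i<\omega}(X+g_i)\neq\emptyset$ for every $A$-indiscernible sequence $(g_i)_{i<\omega}$ in $G$.
\end{enumerate}
\end{fact}

A set as in (5) is called \emph{generic in $G$}. By (2), this does not depend on the choice of $A$. The next statement is a consequence of the independence theorem.

\begin{fact}\label{sum} \cite[Proposition 2.2]{PSW}
Let $k\prec K$ be small, and let $K^{00}_k$ be the smallest subgroup of bounded index of $(K,+)$ which is type-definable over $k$. Then $K^{00}_k$ contains generic types over $k$. Any three such types have realizations $x,y,z$ with $x+y=z$.
\end{fact}

\begin{lem}\label{ratio} (Folklore)
Let $Z\subseteq K$ be definable and generic in $P$. Then every $\lambda\in P$ has the form $(z_1-z_2)/(z_3-z_4)$, with $z_1,\ldots,z_4\in Z\cap P$ and $z_3\neq z_4$.
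\end{lem}

\begin{proof}
As $Z\cap P$ is infinite, it contains a non-constant sequence $(t_i)_{i<\omega}$ which is indiscernible over $\lambda$ and the parameters of $Z$. By Fact \ref{generics}(5), the sets $Z+\lambda t_i$ have a common point in $P$. So $z_1+\lambda t_0=z_2+\lambda t_1$ for some $z_1,z_2\in Z\cap P$, and $\lambda=(z_1-z_2)/(t_1-t_0)$.
\end{proof}

\subsection*{Brauer groups}
The following classical results hold over any field $K$.

\begin{fact}\label{brauer}
\begin{enumerate}
\item If $L/K$ is cyclic, then the kernel of $\Br(K)\to\Br(L)$ is isomorphic to $K^\times/N_{L/K}(L^\times)$.
\item Assume that $\Br(L)=0$ for all finite extensions $L$ of $K$. Then $\gal(K)$ is projective \cite[II.3.1, I.5.9]{S}. If moreover $K$ is perfect, then every homogeneous space of a connected linear algebraic group over $K$ has a $K$-rational point (Steinberg and Springer, see \cite[III.2.3, III.2.4]{S}).
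\item Each projective profinite group is isomorphic to $\gal(K')$ for a PAC field $K'$ (Lubotzky and van den Dries, see \cite[Corollary 23.1.2]{FJ}).
\end{enumerate}
\end{fact}

\section{Defining the powers of the Frobenius}

In this section, we treat the generic elements of the perfect subfield $P$. The only property of splitting fields which we use is their invariance under $\varphi$, so we work with an arbitrary equivalence relation having this property. The passage from $P$ to $K$ is made in the next section.

\begin{setting}\label{setting}
Let $K$ be a simple field. Let $E$ be a $\emptyset$-definable equivalence relation on $K^e\times K^d$, where $e\geq 0$, such that $z\,E\,\varphi(z)$ for all $z$. We write $[c,a]\in K^{eq}$ for the class of $(c,a)$.
\end{setting}

\begin{defn}\label{uniform}
We say that $K$ has \emph{uniform Frobenius} if there is a formula $\rho(x,y;t)$ with the following property. For each $m\geq1$ there is a tuple $t_m$ such that $\rho(x,y;t_m)$ defines the graph of the restriction of $\varphi^m$ to some subset of $K$ containing $P$.
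\end{defn}

\begin{prop}\label{define}
In Setting \ref{setting}, let $c\in P^e$, and let $a$ be generic in $P^d$ over $c$. If $[c,a]\notin\acl(c)$, then $K$ has uniform Frobenius.
\end{prop}

\begin{proof}
Let $\kappa=|T|^+$, and let $x_0$ be generic in $P$ over $c$. By Fact \ref{generics}(2) and (4), we may choose pairs $(a_i,v_i)$ for $i<\kappa$, such that $\tp(a_i/c)=\tp(a/c)$, and $(a_i,v_i)$ is generic in $P^{2d}$ over $c$, $x_0$ and the earlier pairs. Put
$$u_i=a_i-x_0v_i,\qquad b_i=(u_i,v_i).$$
By Fact \ref{generics}(3), $b_i$ is generic in $P^{2d}$ over $cx_0(b_j)_{j<i}$. Hence the family $(b_i)_{i<\kappa}$ is independent over $cx_0$, and it is independent from $x_0$ over $c$. In particular, $x_0$ is generic in $P$ over $c(b_i)_{i<\kappa}$.

\smallskip\noindent
{\bf Claim}. If $x\in P$ and $x\neq x_0$, then $[c,u_i+xv_i]\neq[c,u_i+x_0v_i]$ for some $i<\kappa$.

\smallskip\noindent
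{\em Proof of the claim}. By local character, there is $I\subset\kappa$ with $|I|\leq|T|$ such that $x$ is independent from $(b_j)_{j<\kappa}$ over $cx_0(b_j)_{j\in I}$. Take $i\notin I$. By symmetry and transitivity, $b_i$ is independent from $x$ over $cx_0$, so it is generic over $cx_0x$. Since $x\neq x_0$, the map
$$(u,v)\mapsto(u+x_0v,\;u+xv)$$
is an automorphism of $P^{2d}$. Thus $(a_i,u_i+xv_i)$ is generic in $P^{2d}$ over $c$, and its two halves are independent over $c$. If they had the same class, this class would be independent from itself over $c$, and we would have $[c,a_i]\in\acl(c)$. This is impossible, as $a_i$ realizes $\tp(a/c)$. The claim is proved.

\smallskip
By compactness, there are finitely many indices, which we rename $1,\ldots,n$, and an integer $r$, such that the claim holds for all $x\in\varphi^r(K)\setminus\{x_0\}$, with $i$ among these indices. For $x\in K$ and a tuple $w=(c',u'_1,v'_1,\ldots,u'_n,v'_n)$ in $K$, define
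$$s(x,w)=\bigl([c',u'_1+xv'_1],\ldots,[c',u'_n+xv'_n]\bigr).$$
Since $\varphi$ is a ring homomorphism which maps each $E$-class into itself, we have
\begin{equation}\label{invariance}
s(\varphi(x),\varphi(w))=s(x,w)
\end{equation}
for all $x$ and $w$. Now let $w_0=\varphi^{-r}(c,u_1,v_1,\ldots,u_n,v_n)$, a tuple in $P$, and consider the $w_0$-definable set
$$Z=\{z\in K:\text{ for all }x\in K,\ s(x,w_0)=s(z,w_0)\text{ implies }x=z\}.$$
The element $z_0=\varphi^{-r}(x_0)$ belongs to $Z$. Indeed, if $s(x,w_0)=s(z_0,w_0)$, then $s(\varphi^r(x),\varphi^r(w_0))=s(x_0,\varphi^r(w_0))$ by (\ref{invariance}), and so $\varphi^r(x)=x_0$ by the choice of $r$. By Fact \ref{generics}(3), $z_0$ is generic in $P$ over $w_0$. Hence $Z$ is generic in $P$.

Given $m\geq1$, put $w_m=\varphi^{-m}(w_0)$, and let $\gamma(x,y;w_m,w_0)$ be the formula
$$y\in Z\ \wedge\ s(x,w_m)=s(y,w_0).$$
By (\ref{invariance}), $s(x,w_m)=s(\varphi^m(x),w_0)$. So this formula holds if and only if $y\in Z$ and $y=\varphi^m(x)$. Let $\rho(x,y;w_m,w_0)$ say that there are pairs $(x_j,y_j)$, $j=1,\ldots,4$, satisfying $\gamma(x_j,y_j;w_m,w_0)$, with $x_3\neq x_4$ and
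$$x=\frac{x_1-x_2}{x_3-x_4},\qquad y=\frac{y_1-y_2}{y_3-y_4}.$$
Then $\rho(x,y;w_m,w_0)$ implies $y=\varphi^m(x)$. Conversely, let $x\in P$. By Lemma \ref{ratio}, we can write $\varphi^m(x)=(y_1-y_2)/(y_3-y_4)$ with $y_j\in Z\cap P$. The elements $x_j=\varphi^{-m}(y_j)$ then witness $\rho(x,\varphi^m(x);w_m,w_0)$. As only the parameter $w_m$ depends on $m$, this finishes the proof.
\end{proof}

\subsection*{The tree property}
We now show that uniform Frobenius is incompatible with simplicity, unless the absolute Galois group is procyclic.

\begin{lem}\label{finite ext}
If $K$ has uniform Frobenius, then so does every finite separable extension $L$ of $K$, with the structure induced by its interpretation in $K$.
\end{lem}

\begin{proof}
Let $n=[L:K]$. Since $L/K$ is separable, an element of $L$ generates $L$ over $K$ if and only if its $p$-th power does. The generators form a definable set, so by compactness there is a generator $\alpha\in P_L$.

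Let $z\in P_L$ and $r\geq1$. As $\varphi^{-r}(\alpha)$ is a generator, we can write $\varphi^{-r}(z)=\sum_{j<n}x_j\varphi^{-r}(\alpha)^j$ with $x_j\in K$, and then $z=\sum_{j<n}\varphi^r(x_j)\alpha^j$. Since $r$ is arbitrary, the coordinates of $z$ in the basis $(\alpha^j)_{j<n}$ lie in $P_K$. Hence the set of pairs
$$\Bigl(\sum_{j<n}x_j\alpha^j,\ \sum_{j<n}y_j\varphi^m(\alpha)^j\Bigr),\qquad\text{where }K\models\bigwedge_{j<n}\rho(x_j,y_j;t_m),$$
is the graph of the restriction of $\varphi^m$ to a set containing $P_L$. It is defined uniformly from the parameters $t_m$, $\alpha$ and $\varphi^m(\alpha)$.
\end{proof}

\begin{prop}\label{tree}
Let $K$ be a simple field with uniform Frobenius. Then $K^s=K\Fpbar$.
\end{prop}

\begin{proof}
Suppose not. By Cauchy's theorem and Galois theory, some finite separable extension $L'$ of $K\Fpbar$ has a cyclic extension of prime degree $\ell$. If $\ell\neq p$, let $G$ be the multiplicative group and $\pi(x)=x^\ell$. If $\ell=p$, let $G$ be the additive group and $\pi=\wp$. In both cases, we write the group law of $G$ additively. By Kummer or Artin--Schreier theory, there is
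$$a\in G(L')\setminus\pi G(L').$$
Let $L=K(a)$. By Lemma \ref{finite ext}, $L$ has uniform Frobenius, witnessed by $\rho$ and $(t_m)_{m\geq1}$, say.

Let $R$ be the ring of endomorphisms of $G$ generated by $\varphi$. Thus $R=\mathbb{Z}$ and $\pi=\ell$ in the first case, while $R=\Fp[\varphi]$ and $\pi=\varphi-1$ in the second. In both cases, we have $\ell=0$ and $\varphi^{\ell-1}=1$ in $R/\pi R$. In particular, the definable set $a+\pi G(L)$ contains $\varphi^{(\ell-1)r}(a)$ for all $r$. By compactness it meets $G(P_L)$, so, keeping $L$ fixed, we may assume that $a\in G(P_L)$.

For $j\geq0$, put $m_j=(\ell-1)\ell^j$ and $\theta_j=\varphi^{m_j}-1\in R$. Then
$$\theta_{j+1}=\theta_j\cdot\bigl(1+\varphi^{m_j}+\cdots+\varphi^{(\ell-1)m_j}\bigr)\in\theta_j\pi R,$$
because the second factor is congruent to $\ell$ modulo $\pi$. We claim that
\begin{equation}\label{strict}
\theta_j(a)\notin\theta_{j+1}G(L).
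\end{equation}
Otherwise $\theta_j(a-\pi(b))=0$ for some $b\in G(L)$. Then $a-\pi(b)$ is fixed by $\varphi^{m_j}$, so it lies in $G(\Fpbar)=\pi G(\Fpbar)$. This gives $a\in\pi G(L')$, contrary to the choice of $a$.

The sets
$$S_j=\{y-x: x,y\in G(L)\text{ and }\rho(x,y;t_{m_j})\}$$
are uniformly definable, and satisfy
$$\theta_jG(P_L)\subseteq S_j\subseteq\theta_jG(L).$$
For a binary string $\eta$ of length $j$, define
$$g_\eta=\sum_{i<j}\eta(i)\,\theta_i(a),\qquad X_\eta=g_\eta+S_j.$$
If $\nu$ extends $\eta$, then $g_\nu-g_\eta\in\theta_jG(P_L)$, so $g_\nu\in X_\eta$. Hence the sets $X_\eta$ along any branch are consistent. If $\eta$ and $\nu$ are incomparable, and first differ at $i$, then $X_\eta$ and $X_\nu$ are contained in two cosets of $\theta_{i+1}G(L)$ which differ by $\pm\theta_i(a)$. By (\ref{strict}), they are disjoint.

Finally, attach to each sequence $(n_1,\ldots,n_h)\in\omega^{<\omega}$ the set $X_\eta$ with $\eta=0^{n_1}1\cdots0^{n_h}1$. We obtain an infinitely branching tree of uniformly definable sets, in which branches are consistent and the immediate successors of a node are pairwise disjoint. So $T$ has the tree property, which contradicts simplicity.
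\end{proof}

\begin{cor}\label{dichotomy}
In Setting \ref{setting}, either $\gal(K)$ is procyclic, or $[c,a]\in\acl(c)$ whenever $c\in P^e$ and $a$ is generic in $P^d$ over $c$.
\end{cor}

\begin{proof}
If the second alternative fails, then $K^s=K\Fpbar$ by Propositions \ref{define} and \ref{tree}, and so $\gal(K)$ embeds in $\gal(\Fp)=\hat{\mathbb{Z}}$.
\end{proof}

\section{Simple fields of positive characteristic}

We can now prove the main results. The first one applies in particular to the general polynomial $Y^d+x_1Y^{d-1}+\cdots+x_d$, over any simple field of characteristic $p$.

\begin{thm}\label{thm1}
Let $K$ be a simple field of characteristic $p>0$, and $k\prec K$ a small model. Let $f(x,Y)\in k[x_1,\ldots,x_d,Y]$ be monic in $Y$. In each of the following cases, there is a finite Galois extension $k'$ of $k$ such that $K_{f(a,Y)}\subseteq Kk'$ for all $a\in K^d$ outside a non-generic $k$-definable set:
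\begin{itemize}
\item[(a)] $f$ has its coefficients in $\Fp$.
\item[(b)] $K$ is perfect.
\end{itemize}
\end{thm}

\begin{proof}
Write $f(x,Y)=F(c,x,Y)$, where $F$ has its coefficients in $\Fp$ and is monic in $Y$, and $c$ is a tuple in $k$, taken empty in case (a). In both cases $c$ lies in $P$. By Lemma \ref{splitting}, the relation $E=E_F$ is as in Setting \ref{setting}. If $\gal(K)$ is procyclic, then $E$ has finitely many classes, and they all belong to $\acl(\emptyset)$. So in either alternative of Corollary \ref{dichotomy}, we have $[c,a]\in\acl(c)$ for every $a$ generic in $P^d$ over $c$.

These elements $a$ form a type-definable set, and $\acl(c)$ is small. By compactness, only finitely many classes $[c,a]$ occur. They form a finite set $\Xi$ which is invariant over $c$. Each member of $\Xi$ is definable over $k$, and therefore has the form $[c,a']$ with $a'\in k^d$. Choose one such $a'$ for each member of $\Xi$, and let $k'$ be the compositum of the fields $k_{f(a',Y)}$. The set
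$$X=\{a\in K^d:[c,a]\notin\Xi\}$$
is $c$-definable, it is not generic in $P^d$, and $K_{f(a,Y)}\subseteq Kk'$ for all $a\notin X$. In case (b) we have $P=K$, and we are done.

In case (a), the set $X$ is $\emptyset$-definable and $\varphi(X)\subseteq X$. By Fact \ref{generics}(5), there is an indiscernible sequence $(g_i)_{i<\omega}$ in $P^d$ such that $\bigcap_i(X+g_i)$ does not meet $P^d$. By compactness, this intersection does not meet $\varphi^r(K)^d$ for some $r$. If some $y\in K^d$ belonged to all the sets $X+\varphi^{-r}(g_i)$, then $\varphi^r(y)$ would belong to all the sets $X+g_i$. Hence $\bigcap_i(X+\varphi^{-r}(g_i))$ is empty. The sequence $(\varphi^{-r}(g_i))_{i<\omega}$ is indiscernible, so $X$ is not generic in $K^d$.
\end{proof}

In Theorems \ref{thm2} and \ref{thm3} and their corollaries, the field need not be saturated. The number of extensions with a given Galois group, the indices in Theorem \ref{thm2}(1) when they are finite, and the vanishing of the Brauer group are all expressed by first-order sentences. We may therefore continue to assume saturation when proving these statements.

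\begin{thm}\label{thm2}
Let $K$ be a simple field of characteristic $p>0$.
\begin{enumerate}
\item The group $K^\times/K^{\times n}$ is finite for every $n$ prime to $p$, and so is $K/\wp(K)$.
\item For every $n$, the field $K$ has only finitely many Galois extensions of degree $n$ with solvable Galois group.
\end{enumerate}
In particular, $K$ is bounded if $\gal(K)$ is prosolvable.
\end{thm}

\begin{proof}
(1) Apply Theorem \ref{thm1}(a) to $f=Y^n-x$, and let $L=Kk'$. The set of $a\in K^\times$ such that $Y^n-a$ splits in $L$ is a subgroup which contains all generic elements of $K$ over $k$. Any $\lambda\in K^\times$ is a quotient $(\lambda g)/g$ of two such elements: take $g$ generic over $k\lambda$. Hence $K^\times\subseteq L^{\times n}$. So $K^\times/K^{\times n}$ embeds in the finite group $H^1(\gal(L/K),\mu_n)$. The same argument, with $f=Y^p-Y-x$ and differences in place of quotients, shows that $K/\wp(K)$ is finite, as was already known from \cite{KSW}.

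(2) Let $L$ be a finite separable extension of $K$, and $\ell$ a prime. If $\ell=p$, apply (1) to $L$, and if $\ell\neq p$, apply it to $L(\mu_\ell)$. By Artin--Schreier or Kummer theory, all cyclic extensions of $L$ of degree $\ell$ lie in one finite separable extension of $L$, so there are finitely many of them. A solvable extension of $K$ of degree $n$ is the top of a tower of at most $\log_2n$ cyclic extensions, of prime degrees dividing $n$. By induction on the length, there are finitely many such towers.
\end{proof}

As a first corollary, we recover the theorem of \cite{CFTY}.

\begin{cor}
An infinite stable field of positive characteristic is separably closed.
\end{cor}

\begin{proof}
The additive and multiplicative groups of an infinite stable field have no proper definable subgroups of finite index \cite[Theorem 5.10]{Po}. So the groups in Theorem \ref{thm2}(1) are trivial, for the field and all its finite extensions. If its absolute Galois group were non-trivial, then some finite extension, containing $\mu_\ell$ if $\ell\neq p$, would have a cyclic extension of prime degree $\ell$. This is excluded by Kummer and Artin--Schreier theory.
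\end{proof}

We turn to the Brauer group. Once Theorem \ref{thm2} is available, the case $\ell\neq p$ of the next lemma follows by the argument of Pillay, Scanlon and Wagner \cite{PSW}. The case $\ell=p$ needs a separate proof, as $K$ may be imperfect.

\begin{lem}\label{norm}
Let $K$ be a simple field of characteristic $p>0$, and $L/K$ a cyclic extension of prime degree $\ell$. If $\ell\neq p$, assume that $\mu_\ell\subset K$. Then $N_{L/K}(L^\times)=K^\times$.
\end{lem}

\begin{proof}
Suppose first that $\ell\neq p$. Write $L=K(\alpha)$ with $\alpha^\ell=a\in K$, and let $\lambda\in K^\times$. Let $k\prec K$ be a small model containing $a$ and $\lambda$. By Theorem \ref{thm2}, the group $H=K^{\times\ell}$ has finite index, so each of its cosets meets $k^\times$. A generic type over $k$ contained in $K^{00}_k$ lies in one of these cosets. Multiplication by an element of $k^\times$ preserves both genericity over $k$ and the group $K^{00}_k$. Hence every coset of $H$ contains such a type. Applying Fact \ref{sum} to types in $H$, $-aH$ and $\lambda H$, we obtain $x,y,z\in K^\times$ with
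$$x^\ell-ay^\ell=\lambda z^\ell.$$
Thus $\lambda$ is the norm of $(x-y\alpha)/z$.

Suppose now that $\ell=p$. Write $L=K(\alpha)$ with $\wp(\alpha)=a\in K$, and let $W=\wp(K)$. For $x\in K$, the norm of $x-\alpha$ is $\wp(x)-a$, so $W-a\subseteq N_{L/K}(L^\times)$. Let $W^\perp$ be the group of additive homomorphisms $K\to\Fp$ which vanish on $W$. It is finite by Theorem \ref{thm2}.

If $\lambda\in K^\times$ and $W+\lambda W\neq K$, then there is a non-zero $\psi\in W^\perp$ such that the map $x\mapsto\psi(\lambda x)$ also belongs to $W^\perp$. These two maps determine $\lambda$, since $\psi\neq0$. Hence $W+\lambda W=K$ for all but finitely many $\lambda$. For such a $\lambda$, choose $w,w'\in W$ with $w-\lambda w'=(1-\lambda)a$. Then $\lambda=(w-a)/(w'-a)$ is a norm. So the norms form a cofinite subgroup of the infinite group $K^\times$, and this subgroup is all of $K^\times$.
\end{proof}

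\begin{thm}\label{thm3}
Let $K$ be a simple field of characteristic $p>0$. Then $\Br(K)=0$, and $\gal(K)$ is projective. In particular, $\gal(K)$ is isomorphic to the absolute Galois group of a PAC field.
\end{thm}

\begin{proof}
The Brauer group is torsion, so suppose that $\beta\in\Br(K)$ has prime order $\ell$. Let $L$ be a finite Galois extension of $K$ which splits $\beta$, and which contains $\mu_\ell$ if $\ell\neq p$. Let $K_0$ be the fixed field of a Sylow $\ell$-subgroup of $\gal(L/K)$. As $[K_0:K]$ is prime to $\ell$, the field $K_0$ does not split $\beta$. If $\ell\neq p$, then $\mu_\ell\subset K_0$, because $[K_0(\mu_\ell):K_0]$ is a power of $\ell$ dividing $\ell-1$.

Choose a tower $K_0\subset K_1\subset\cdots\subset K_n=L$ of cyclic extensions of degree $\ell$. Each $K_i$ is simple. By Lemma \ref{norm} and Fact \ref{brauer}(1), each map $\Br(K_i)\to\Br(K_{i+1})$ is injective. So $L$ does not split $\beta$, a contradiction.

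Hence $\Br(K)=0$. The same holds for all finite extensions of $K$, and the remaining assertions follow from Fact \ref{brauer}(2) and (3).
\end{proof}

\subsection*{Division rings and homogeneous spaces}
Supersimple division rings are commutative \cite{PSW}. For simple theories, Milliet proved the following.

\begin{fact}\label{milliet} \cite{Mi}
A division ring of positive characteristic whose theory is simple has finite dimension over its centre.
\end{fact}

\begin{cor}
Every division ring of positive characteristic whose theory is simple is commutative.
\end{cor}

\begin{proof}
The centre is definable, so it is either finite or a simple field. In both cases its Brauer group is trivial, by Wedderburn's theorem or by Theorem \ref{thm3}. Now apply Fact \ref{milliet}.
\end{proof}

Theorem \ref{thm3} and Fact \ref{brauer}(2) also give the following instances of the PAC axioms.

\begin{cor}
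Let $K$ be a simple field of positive characteristic. Then every Severi--Brauer variety over $K$ has a $K$-rational point. If $K$ is perfect, the same is true of every homogeneous space of a connected linear algebraic group over $K$.
\end{cor}

\subsection*{Invariant measures}
The group $K^d$ is abelian, hence amenable, so its definable subsets carry translation invariant finitely additive probability measures. Such a measure induces a regular Borel measure on the space of types over any small model.

\begin{thm}\label{thm4}
Let $K$ be a perfect simple field of positive characteristic, $k\prec K$ a small model, and $\mu$ a translation invariant probability measure on the definable subsets of $K^d$. Then, for $\mu$-almost every type $\tp(a/k)$, the restriction map
$$\gal\bigl(k(a)^{alg}\cap K\bigr)\to\gal(k)$$
is an isomorphism.
\end{thm}

\begin{proof}
Let $X$ be a non-generic definable set. By Fact \ref{generics}(5) and compactness, there are an integer $n$ and an infinite sequence of translates of $X$, any $n$ of which have empty intersection. Hence $N\mu(X)\leq n-1$ for all $N$, and $\mu(X)=0$. By regularity, almost every type over $k$ is generic.

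Let $a$ be generic over $k$, and $F=k(a)^{alg}\cap K$. The restriction map is onto, since $k$ is relatively algebraically closed in $K$. The field $F^{alg}=k(a)^{alg}$ is generated over $k(a)$ by the roots of the polynomials $f(a,Y)$, where $f\in k[x,Y]$ is monic in $Y$. So $KF^{alg}=Kk^{alg}$ by Theorem \ref{thm1}(b). As $F$ is perfect and relatively algebraically closed in $K$, the fields $K$ and $F^{alg}$ are linearly disjoint over $F$. Therefore $F^{alg}=Fk^{alg}$, and the restriction map is injective.
\end{proof}

In other words, $k(a)^{alg}\cap K$ is almost surely the fixed field of a section of $\gal(k(a))\to\gal(k)$. Suppose for instance that $\gal(k)$ is the universal Frattini cover of a finite group $\gal(k_1/k)$, and let $L\supseteq k_1$ be a finite Galois extension of $k(a)$. The image of the section in $\gal(L/k(a))$ is then minimal among the subgroups which map onto $\gal(k_1/k)$. So $K\cap L$ is almost surely maximal among the intermediate fields of $L/k(a)$ which are regular over $k$. These are the absorbing states of the Markov chain in \cite[Section 3]{ChRa}, where $K$ is assumed to be PAC.

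\subsection*{Concluding Remarks and Questions}

(1) Is every simple field of positive characteristic bounded? By Theorem \ref{thm1}, it would be enough to show that every finite separable extension is contained in the splitting field of a generic polynomial whose degree is bounded in terms of the degree of the extension. For $Y^n-x$, the group structure of $K^\times$ carried us from generic parameters to arbitrary ones. We do not know a substitute for this when the Galois group is not solvable.

\medskip
(2) Simplicity cannot be weakened to NSOP$_1$ in Theorem \ref{thm2}, since an $\omega$-free PAC field has infinitely many cyclic extensions of each prime degree.

\medskip
(3) Does Theorem \ref{thm1} hold for all $f$ when $K$ is imperfect? Our proof needs the coefficients of $f$ to lie in $P$, and it needs them to be fixed by $\varphi$ in order to pass from $P$ to $K$.

\medskip
(4) Let $K$ be a perfect simple field of positive characteristic, in the language of rings. Is $\mathrm{SL}_2(K)$ definably amenable? By \cite{ChRa}, this would follow from the conjecture that $K$ is bounded and PAC.

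\end{document}
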